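# Bergman–Einstein rigidity for Stein spaces with boundary of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A normal Stein space of dimension $n\ge2$ with compact smooth pseudoconvex boundary of finite type has an Einstein Bergman metric only if it is the ball. This proves the generalized Cheng conjecture of Huang–Xiao, stated at the end of the paper of Huang–Li. It also proves the Cheng–Yau conjecture for finite type domains in $\mathbb C^n$ in every dimension.

## 1. Results

Throughout, $n\ge 2$, $m=n+1$, $\mathbb B\subset\mathbb C^n$ is the unit ball and $\mathbb S=\partial\mathbb B$. Let $Y$ be a normal Stein space of dimension $n$. Let $\Omega\Subset Y$ be a connected Stein open set with $C^\infty$ boundary contained in $\operatorname{Reg}Y$, and put $X=\operatorname{Reg}\Omega$. This setting includes the smoothly bounded pseudoconvex domains in $\mathbb C^n$ and the normal Stein spaces considered by Huang–Li [HL]. The space $A^2(X)$ of square integrable holomorphic $n$-forms defines the Bergman kernel $K$ and the Bergman metric of $X$.

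**Theorem 1.** *Suppose $\partial\Omega$ has finite D'Angelo type. Then the Bergman metric of $X$ is Einstein if and only if $\Omega$ is biholomorphic to $\mathbb B$.*

The first half of the proof gives a local statement.

**Theorem 2.** *If the Bergman metric of $X$ is Einstein, then every boundary point of finite type is strongly pseudoconvex. No type condition is needed at the other boundary points.*

### Previous results

The following are the best results known to me. Attributions are from memory.

* Cheng's conjecture for strongly pseudoconvex domains was proved by Fu–Wong and Nemirovski–Shafikov for $n=2$, and by Huang–Xiao [HX] for all $n$.
* For Stein spaces with strongly pseudoconvex boundary, Huang–Li [HL] proved that the boundary is spherical, and that $\Omega\cong\mathbb B$ if $\Omega$ is nonsingular.
* With singularities, the conjecture was known for finite ball quotients, hence for algebraic boundaries. Ebenfelt–Xiao–Xu treated abelian groups. Ganguly–Sinha treated general groups in dimension two and, I believe, later in all dimensions.
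* For weakly pseudoconvex domains, Savale–Xiao settled finite type in $\mathbb C^2$. Hsiao–Huang–Li settled real analytic and h-extendible boundaries in $\mathbb C^n$.

Theorem 1 needs no analyticity, algebraicity or h-extendibility, and no assumption on the singularities or on $\pi_1(\partial\Omega)$. I do not settle the case of boundaries containing points of infinite type.

### Method

Section 3 proves a formal reflection principle at a smooth finite type point. It replaces the Mir–Zaitsev extension theorem used by Hsiao–Huang–Li. As in their work, the contradiction then comes from an egg domain.

Section 4 continues the Bergman kernel meromorphically far beyond a spherical boundary. Its poles lie on immersed complex hyperplanes, and the Einstein equation obstructs their self-intersections. Section 5 produces a forbidden self-intersection whenever the boundary is not a finite quotient of the sphere. It uses Zalcman rescaling and a recurrence argument in the spirit of work of Fried and Frances on similarity and conformal structures.

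## 2. Preliminaries

After shrinking $Y$, embed it in some $\mathbb C^N$. The set $\Omega\setminus X$ is finite, and $X$ is connected and carries a complete Kähler metric. We normalize the norm of an $n$-form to be the Lebesgue $L^2$ norm of its coefficient. The Hörmander–Demailly theorem [De] gives two facts.

**(H1)** There is a bounded operator $S$ from $\bar\partial$-closed $L^2$ forms of type $(n,1)$, for the metric induced by $\mathbb C^N$, to $A^2(X)^\perp$, with $\bar\partial S\beta=\beta$. If $\sigma,\bar\partial\sigma\in L^2$, the Bergman projection of $\sigma$ is $\sigma-S\bar\partial\sigma$.

**(H2)** Let $\psi:X\to[0,1]$ be smooth and plurisubharmonic, and suppose $i\partial\chi\wedge\bar\partial\chi\le c\,i\partial\bar\partial\psi$. If $\alpha$ is a holomorphic $n$-form near $\operatorname{supp}\chi$, then $\bar\partial u=\bar\partial\chi\wedge\alpha$ has a solution with $\|u\|^2\le C_0c\int_{\operatorname{supp}d\chi}|\alpha|^2$, where $C_0$ is universal.

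We use the following local theorem of Fu–Wong, Huang–Xiao and Huang–Li. It is the content of the argument in [HL] from Lemma 3.2 through Section 4.

**(L)** *Let $D\Subset\mathbb C^n$ be smooth and strongly pseudoconvex, with Bergman kernel $k_D$. Let $k=k_D+\varphi$ on the diagonal, where $\varphi$ is smooth up to the boundary near $p\in\partial D$. If $i\partial\bar\partial\log k$ is Einstein near $p$, then near $p$ the boundary is spherical and $\det(\partial\bar\partial\log k)=C_nk$, where $C_n=m^n\pi^n/n!$.*

**Proposition 3.** *Suppose the Bergman metric of $X$ is Einstein. Then $\partial\Omega$ is spherical near every strongly pseudoconvex point. In local coordinates, with $\xi=\bar w$, the coefficient $k(z,\xi)$ of $K(z,w)$ satisfies*
$$\det\big(\partial_{z_i}\partial_{\xi_j}\log k\big)=C_nk. \tag{1}$$

*Proof.* Let $p$ be a strongly pseudoconvex point. Such points exist: maximize the Euclidean norm on $\overline\Omega$. Choose a small strongly pseudoconvex $D\subset X$ that agrees with $\Omega$ near $p$. Choose a cutoff $\chi$, equal to $1$ near $p$ and supported where the two domains agree. For $\alpha\in A^2(X)$,
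$$\chi\alpha=P_D(\chi\alpha)+S_D(\bar\partial\chi\wedge\alpha),$$
where $P_D$ and $S_D$ are the Bergman projection and Kohn's solution operator of $D$. For $w$ near $p$, write the value of the last term at $w$ as $\langle\alpha,e_w\rangle$ with $e_w\in A^2(X)$. By (H1),
$$K(\cdot,w)-\chi K_D(\cdot,w)=e_w-S\big(\bar\partial\chi\wedge K_D(\cdot,w)\big).$$
Kohn's local estimates and Kerzman's off-diagonal regularity theorem on $D$ [FK, Ke] show that all $w$-derivatives of the right side are bounded in $L^2(X)$.

Thus, for a small smooth one-sided neighborhood $V$ of $p$, all pure $w$-derivatives of $K-K_D$ lie in $L^2(V\times V)$. By Hermitian symmetry, so do all pure $z$-derivatives. Applying a Sobolev extension operator in each factor and taking Fourier transforms shows that $K-K_D$ is smooth on $\overline V\times\overline V$.

Now (L) applies. Equation (1) is coordinate invariant, so it holds everywhere by polarization and analytic continuation. ∎

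## 3. Points of finite type

Let $0\in M=\partial\Omega$ be a point of finite type, in local coordinates $Z$, with $\Omega=\{r>0\}$. A hat denotes the Taylor series at $0$. Finite type implies that $\hat r$ vanishes on no nonconstant formal holomorphic curve. Put
$$G(u)=\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix},\qquad J(u)=(-1)^n\det G(u),\qquad \lambda=J(r)|_M\ge0 .$$
The strongly pseudoconvex locus is $\Sigma=\{\lambda>0\}$.

**Lemma 4** (cf. Nicoara). $\hat\lambda\ne0$.

*Proof.* By Catlin [Ca, Theorem 9.2], there are $c>0$, $\epsilon\in(0,1)$ and, for small $\delta$, smooth functions $\phi_\delta$ with $|\phi_\delta|\le1$ whose complex Hessian is at least $c\delta^{-2\epsilon}$ on $\{0<r<\delta\}$ in a fixed neighborhood of $0$. The function
$$\phi_\delta-4\delta^{-\epsilon}|Z|^2-64(r/\delta-1/2)^2$$
has an interior maximum on $\{|Z|^2\le\delta^\epsilon,\ |r/\delta-1/2|\le1/4\}$.

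If $\hat\lambda=0$, then $\lambda=O(\delta^{n-1})$ at the nearest point of $M$. Hence at the maximum there is a unit vector $v$ with $\partial r(v)=0$ and $\partial\bar\partial r(v,\bar v)=O(\delta)$. The Hessian test gives $c\delta^{-2\epsilon}\le4\delta^{-\epsilon}+O(1)$, which fails for small $\delta$. ∎

### 3.1. A formal reflection principle

**Proposition 5.** *If $\Sigma$ is spherical, there are $f_1,\dots,f_{n-1},g\in\mathbb C[[Z]]$ vanishing at $0$, signs $\epsilon_j$, and a real formal series $b$ with $b(0)>0$, such that*
$$b\,\hat r=\operatorname{Im}g-\sum\epsilon_j|f_j|^2 .$$

*Proof.* **Step 1: divisibility.** Let $R=\mathbb C[[Z]]$, $\mathsf K=\operatorname{Frac}R$ and $A=\mathbb C[[Z,\bar Z]]/(\hat r)$. We may assume $r_{\bar Z_n}(0)\neq0$, so that $A=R[[\bar Z_1,\dots,\bar Z_{n-1}]]$. Thus $A$ is factorial and primes of $R$ remain prime in $A$. The same holds for primes of $\bar R$. The elements of $\operatorname{Frac}A$ annihilated by the CR vector fields are those of $\mathsf K$.

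We claim:
$$\text{no prime of }R\text{ divides a nonzero element of }\bar R\text{ in }A. \tag{2}$$
Otherwise $\pi-e\bar\sigma=c\hat r$ for primes $\pi,\sigma\in R$, a unit $e$ and a series $c$. Setting $\bar Z=0$ shows that $c$ is a unit and that $\pi$ is a unit multiple of $\hat r(Z,0)$. Setting $Z=0$ shows the same for $\sigma$. So $\hat r\in(\pi,\bar\pi)$, contradicting finite type.

**Step 2: a flat connection.** Near $\Sigma$, apply Fefferman's recursion [Fe]:
$$u^{(1)}=rJ(r)^{-1/m},\qquad u^{(s)}=u^{(s-1)}\Big(1+\frac{1-J(u^{(s-1)})}{s(n+2-s)}\Big),\quad s=2,3 .$$
The defining function $u=u^{(3)}$ satisfies $J(u)=1+O(r^3)$, and this property determines it modulo $r^4$. On $\Sigma$ set
$$G_0=\lambda^{1/m}G(u),\qquad \Theta_j=(\partial_jG(u))G(u)^{-1},\qquad \Theta=\sum\Theta_j\,dZ_j .$$
The entries of these matrices are smooth functions on $M$ divided by powers of $\lambda$. Also $\det G_0=(-1)^n\lambda$.

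Near a point of $\Sigma$, a CR equivalence with the sphere extends holomorphically to the side $r>0$. Choose a homogeneous lift $F=(F_0,\dots,F_n)$ whose Wronskian matrix $\mathbf F$, with rows $F,\partial_1F,\dots,\partial_nF$, has determinant $1$. For $\eta_0=\operatorname{diag}(1,-1,\dots,-1)$ we have $G(F\eta_0F^*)=\mathbf F\eta_0\mathbf F^*$. So $J(F\eta_0F^*)=1$, and therefore $u=F\eta_0F^*+O(r^4)$.

It follows that $G(u)=\mathbf F\eta_0\mathbf F^*$ and $\Theta=d\mathbf F\,\mathbf F^{-1}$ on $\Sigma$. Hence each $\Theta_j$ is CR, its top row is the $j$-th unit vector (indices run from $0$ to $n$), and
$$d\Theta=\Theta\wedge\Theta,\qquad dG_0=\Theta G_0+G_0\Theta^*+\frac{d\lambda}{m\lambda}G_0 . \tag{3}$$
After multiplication by a large power of $\lambda$, these are identities between smooth objects on $M$. By Lemma 4 they pass to Taylor series in $\operatorname{Frac}A$. We work there for the rest of this proof, without changing notation. The entries of $\Theta_j$ then lie in $\mathsf K$.

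**Step 3: solving the connection.** Write $\lambda=h\lambda_1$, where $h\in R$ and $\lambda_1$ has no prime factor from $R$. Let $\mathcal A\subset\operatorname{Frac}A$ be the ring of fractions whose denominators have no prime factor from $R$. It is stable under differentiation, contains $1/\lambda_1$, and satisfies $\mathcal A\cap\mathsf K=R$.

Consider the integrable connection $\nabla=d-\Theta-dh/(mh)$. By (3),
$$\nabla(G_0v)=G_0\Big(dv+\Theta^*v+\frac{d\lambda_1}{m\lambda_1}v\Big).$$
So the $R$-module $\mathcal E=\mathsf K^m\cap G_0\mathcal A^m$ is stable under each $\nabla_{\partial/\partial Z_j}$. Choose $0\neq q\in R$ such that $qG_0$ and $qG_0^{-1}$ have entries in $\mathcal A$. Then $qR^m\subset\mathcal E\subset q^{-1}R^m$, so $\mathcal E$ is finitely generated of rank $m$.

A finitely generated $\mathbb C[[Z]]$-module with an integrable connection has a basis of horizontal elements [Ka, Proposition 8.9]. Take these as the columns of a matrix and multiply it by a suitable element of $\mathsf K$. We obtain $\mathbf Y\in GL_m(\mathsf K)$ whose top row $y$ lies in $R^m$ and has no common factor, with
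$$d\mathbf Y=(\Theta+\vartheta)\mathbf Y$$
for a scalar form $\vartheta$. The top row of this equation shows that the Wronskian matrix $\mathbf W$ of $y$ has $\det\mathbf W=\det\mathbf Y\ne0$.

By (3), the differential of the Hermitian matrix $\mathbf Y^{-1}G_0(\mathbf Y^*)^{-1}$ is a scalar form times that matrix. So this matrix is a scalar multiple of a constant invertible Hermitian matrix $\eta$. The top left entry of $G_0$ is zero. Consequently
$$P:=y\eta y^*=a\hat r\quad\text{in }\mathbb C[[Z,\bar Z]]$$
for a real series $a$.

**Step 4: $a$ is a unit.** In $A$ we have
$$a^m\lambda=J(P)=(-1)^n\det\eta\;\det\mathbf W\;\overline{\det\mathbf W}.$$
If $a$ is not a unit then, being real, it has a prime factor $\pi\in R$. The top row of $G(P)$ is $y\eta\mathbf W^*=(0,a\,r_{\bar1},\dots,a\,r_{\bar n})$ in $A$. Thus $\pi$ divides $y\det\mathbf W^*$. By (2), $\pi$ divides $y$, a contradiction.

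Changing the sign of $\eta$ if necessary, we have $a(0)>0$. Since $dP(0)\ne0$, the vector $y(0)$ is a nonzero null vector of $\eta$. Complete it to a hyperbolic pair and diagonalize $\eta$ on the orthogonal complement. In this basis $y=y_0(1,f,g)$ with $y_0$ a unit, and $P=|y_0|^2(\operatorname{Im}g-\sum\epsilon_j|f_j|^2)$. ∎

### 3.2. A normal form

By finite type, the ideal $(f,g)$ contains a power of the maximal ideal, say the $l$-th. Truncate $f,g$ at degree $2l+2$. By Nakayama's lemma the resulting polynomials $f^\flat,g^\flat$ generate the same ideal, so $|Z|^l\lesssim|f^\flat|+|g^\flat|$.

Since $dg(0)\ne0$, we can take coordinates $(z,w)$ with $w=g^\flat$. From now on write $f(z)=f^\flat(z,0)$. This is a finite holomorphic map germ of $(\mathbb C^{n-1},0)$, and $f^\flat=f+O(|w|)$. After multiplying $r$ by a positive smooth function,
$$r=\operatorname{Im}w-\sum\epsilon_j|f_j(z)|^2+o\big(|w|+|f(z)|^2\big). \tag{4}$$

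Take a proper representative of $f$ with $f^{-1}(0)=\{0\}$. It is a covering off a hypersurface $\{\Delta=0\}$. Let $\Delta_0$ be the lowest homogeneous part of $\Delta$, and put $\mathcal O=\{\Delta_0\ne0\}$. For compact $C\subset\mathcal O$, the set $tC$ misses $\{\Delta=0\}$ for all small complex $t\ne0$. Shrinking loops therefore defines a monodromy representation of $\pi_1(\mathcal O)$.

*All $\epsilon_j$ equal $1$.* Over a small ball in $\mathcal O$, use $(u,\tau)=(f/t,w/t^2)$ as coordinates on one sheet. As $t\downarrow0$, $r/t^2$ converges locally uniformly to $\operatorname{Im}\tau-\sum\epsilon_j|u_j|^2$. If some $\epsilon_j=-1$, the limit domain contains a compact Hartogs figure whose hull leaves its closure. This persists for small $t$ and contradicts the pseudoconvexity of $\Omega$.

*If the monodromy is trivial, then $0$ is strongly pseudoconvex.* In that case, for $u$ in a small ball in $\mathcal O$ and $0<|t|<t_0$, there is a holomorphic $z(t,u)$ with $f(z(t,u))=tu$. It extends across $t=0$ with $z(0,u)=0$. Differentiation gives $f'(0)z_t(0,u)=u$. So $f'(0)$ is invertible, and (4) gives the assertion.

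### 3.3. Proof of Theorem 2

Suppose the metric is Einstein and $0$ is not strongly pseudoconvex. By Proposition 3, the preceding discussion applies. Meridians normally generate $\pi_1(\mathcal O)$. So there is a smooth point $u^0$ of the reduced hypersurface $\{\Delta_0=0\}$ whose meridian has nontrivial monodromy. After a unitary change, the tangent hyperplane there is $\{u_1=u_1^0\}$.

**Scaling.** Define maps $T_j(z,w)=(u,\tau)$ by
$$f(z)=t_j(u^0+s_ju),\qquad w=t_j^2\big(s_j^2\tau+2is_j\,u\cdot\overline{u^0}+i|u^0|^2\big).$$
Then $\operatorname{Im}w-|f|^2=(s_jt_j)^2(\operatorname{Im}\tau-|u|^2)$. Write $u=(u_1,u')$ and $Q_j=\{1/j<|u_1|<j,\ |u'|<j\}$. First choose $s_j>0$ so small that $u^0+s_j\overline{Q_j}\subset\mathcal O$ and its core circle is a meridian. Then choose $t_j>0$ so small that:

* $f$ is a covering over $t_j(u^0+s_jQ_j)$, with nontrivial monodromy;
* $N_j=\{|T_j|\le3j\}$ is compact in the coordinate neighborhood;
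* $\big|r/(s_jt_j)^2-(\operatorname{Im}\tau-|u|^2)\big|\le1/j$ on $N_j$, which is possible by (4).

Along a subsequence, these coverings have a component of a fixed degree $\nu\ge2$. Since $\pi_1(Q_j)=\mathbb Z$, we obtain injective holomorphic maps $\Psi_j$, on open sets exhausting $\{(v,u',\tau)\in\mathbb C^n:v\ne0\}$, with
$$T_j\Psi_j(v,u',\tau)=(v^\nu,u',\tau).$$
Let $D=\{\operatorname{Im}\tau>|v|^{2\nu}+|u'|^2\}$ and $D^*=D\setminus\{v=0\}$. The map
$$\zeta=\Big(v\Big(\frac2{\tau+i}\Big)^{1/\nu},\ \frac{2u'}{\tau+i},\ \frac{\tau-i}{\tau+i}\Big)$$
identifies $D$ with the egg $E_\nu=\{|\zeta_1|^{2\nu}+|\zeta_2|^2+\dots+|\zeta_n|^2<1\}$.

**Claim:** $\Psi_j^*K\to K_D$ on $D^*$, locally uniformly with all derivatives.

Every compact subset of $D^*$ eventually lies in $\Psi_j^{-1}(\Omega)$, and $A^2(D^*)=A^2(D)$. Montel's theorem and the extremal property of the kernel give local uniform bounds, and $\limsup\Psi_j^*K\le K_D$ on the diagonal.

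For the reverse inequality, let $\alpha$ be the pullback of a polynomial $n$-form in $\zeta$. Such forms are holomorphic on $\{\operatorname{Im}\tau>-1\}$ and dense in $A^2(D)$. Put $x=u_1/(\tau+i)$. On $\{\operatorname{Im}\tau\ge|u|^2-1/2\}$ we have $|x|\le1$, and $x\to0$ at infinity.

Fix a small $\delta>0$. Let $\chi_\delta=\chi(|x|/\delta)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For large $j$, the form $(\Psi_j)_*(\chi_\delta\alpha)$ extends by zero to a smooth form on $X$. Its norm tends to $\|\chi_\delta\alpha\|_{L^2(D)}$.

For large $j$ we also have $|x\circ T_j|<\delta/4$ near $\Omega\cap\partial N_j$. So a regularized maximum of $|x\circ T_j|^{1/\nu}$ and $(\delta/2)^{1/\nu}$ extends by a constant to a smooth plurisubharmonic function $\psi:X\to[0,1]$. We arrange that $\psi=|x\circ T_j|^{1/\nu}$ on the part of $\Omega\cap N_j$ where $|x\circ T_j|\ge\delta$. Then
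$$i\partial\chi_\delta\wedge\bar\partial\chi_\delta\le C\delta^{-1/\nu}\,i\partial\bar\partial\psi .$$
Since $|\zeta_1|^\nu=2|x|$, we have $\int_{D\cap\{|x|\le2\delta\}}|\alpha|^2=O(\delta^{2/\nu})$. By (H2), for large $j$ the cut-off form can be made holomorphic on $X$ by a correction of squared norm $O(\delta^{1/\nu})$.

Fix a point $a\in D^*$. For small $\delta$ the pulled-back correction is holomorphic on a fixed ball about $a$, so its value at $a$ is $O(\delta^{1/(2\nu)})$. Let $j\to\infty$ and then $\delta\to0$. This gives $\liminf\Psi_j^*K(a,a)\ge|\alpha(a)|^2/\|\alpha\|^2$. Hence the kernels converge on the diagonal. Montel's theorem and polarization prove the claim.

**Contradiction.** By the claim, the kernel of $E_\nu$ satisfies (1). For a bounded complete Reinhardt domain of volume $V$, orthogonality of monomials gives
$$\frac{\det(\partial\bar\partial\log k)}{k}(0)=\frac{V^{n+1}}{\prod_j\int|\zeta_j|^2}.$$
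After a diagonal linear change, $E_\nu$ has the volume of $\mathbb B$ and its $n$ second moments are equal. Among sets of this volume, $\mathbb B$ is the unique minimizer of $\int|\zeta|^2$ up to null sets. As $E_\nu$ is not an ellipsoid, the displayed quantity is strictly smaller than its value $C_n$ for $\mathbb B$. This contradicts (1). ∎

## 4. Poles of the continued kernel

Call a projective transformation *nonquadratic* if the minimal polynomial of a representing matrix has degree at least $3$. A dot denotes the bilinear product.

### 4.1. The crossing obstruction

**Lemma 6.** *Let $\psi_1,\dots,\psi_l$ be holomorphic maps to $\mathbb C^n$, defined near $z^0\in\mathbb C^n$, with distinct values at $z^0$. Suppose that $\psi_1=\mathrm{id}$, that $\psi_2=\gamma$ is a nonquadratic projective transformation, and that $z^0\cdot\xi^0=\gamma(z^0)\cdot\xi^0=1$. Then no germ at $(z^0,\xi^0)$ of the form*
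$$k=\sum_i\frac{c_i(z)}{(1-\psi_i(z)\cdot\xi)^{m}}+h(z,\xi),$$
*with $c_i,h$ holomorphic and $c_i(z^0)\ne0$, satisfies (1).*

*Proof.* Put $Z=(1,z)$ and $\Xi=(1,-\xi)$, and write $\gamma$ also for a representing matrix. Set
$$p=Z\cdot\Xi,\qquad q=\gamma Z\cdot\Xi,\qquad \mathcal C=\{p=q=0\}.$$
Since $Z$ and $\gamma Z$ are independent, so are $d_\xi p$ and $d_\xi q$ on $\mathcal C$. Thus $\mathcal C$ is smooth and submerses onto $z$-space. For generic $Z$ the vectors $Z,\gamma Z,\gamma^2Z$ are independent. Moving the base point within $\mathcal C$, we may therefore assume
$$\gamma^2Z\cdot\Xi\ne0 . \tag{5}$$
We may also assume that each denominator either vanishes on all of $\mathcal C$ or is nonzero at the base point. Absorb the terms of the second kind into $h$.

The remaining denominators are $m$-th powers of $1-\psi_i\cdot\xi=a_ip+b_iq$, with $a_i,b_i$ holomorphic. Differentiating in $\xi$ gives $(1,\psi_i)=a_iZ+b_i\gamma Z$ at the base point, so the ratios $(a_i:b_i)$ are distinct there. Freeze the coefficients at the base point and put
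$$L(p,q)=\log\sum c_i(a_ip+b_iq)^{-m}.$$
The sum has poles along both axes, so $L_q/L_p$ is nonconstant. As $\nabla L$ is homogeneous of degree $-1$, it is a dominant rational map. Hence $\det\operatorname{Hess}L\not\equiv0$.

By (5), $d_zp$ and $d_zq$ are independent. At the base point, the common kernels of $dp,dq$ in the $z$- and $\xi$-directions are
$$N=\{v\in 0\times\mathbb C^n: v\cdot\Xi=\gamma v\cdot\Xi=0\},\qquad N'=\{v'\in0\times\mathbb C^n: Z\cdot v'=\gamma Z\cdot v'=0\}.$$
On $N\times N'$ the mixed Hessians of $p,q$ are $P(v,v')=v\cdot v'$ and $Q(v,v')=\gamma v\cdot v'$. The pairing $P$ is nondegenerate. Indeed, if $v\in N$ annihilates $N'$, then $v\in\operatorname{span}(Z,\gamma Z)$. Now (5) forces $v\in\mathbb CZ$, so $v=0$.

Since $L_q/L_p$ is nonconstant, it follows that $\det(L_pP+L_qQ)\not\equiv0$. For $n=2$ this empty determinant is $1$.

Take coordinates $(p,q,y)$ centered at the base point, and fix a generic $(p_0,q_0)$. The function $\log\big(\epsilon^mk(\epsilon p,\epsilon q,y)\big)$ is holomorphic in $(\epsilon,p,q,y)$ near $(0,p_0,q_0,0)$, and equals $L$ when $\epsilon=0$, $y=0$. In the $z$- and $\xi$-directions choose frames whose first two vectors are dual to $dp,dq$ and whose other vectors annihilate both. At $(\epsilon p_0,\epsilon q_0,0)$ the mixed Hessian of $\log k$ is
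$$\begin{pmatrix}\epsilon^{-2}(\operatorname{Hess}L+O(\epsilon))&O(\epsilon^{-1})\\ O(\epsilon^{-1})&\epsilon^{-1}(L_pP+L_qQ+O(\epsilon))\end{pmatrix}.$$
Its determinant has exact order $\epsilon^{-(n+2)}$. But $k=O(\epsilon^{-(n+1)})$, so (1) fails. ∎

### 4.2. Charts on caps

For the rest of the paper, $\partial\Omega$ is strongly pseudoconvex and spherical, and $M$ is one of its components. Put $\mathcal G=\operatorname{Aut}\mathbb B=PU(n,1)$.

A *chart* is a smooth CR local diffeomorphism, not necessarily injective, from a connected open subset of $\mathbb S$ to $M$. By the Poincaré–Alexander theorem, charts differ locally by elements of $\mathcal G$. In particular they obey the identity theorem.

A *cap* is a $\mathcal G$-image of $U=\{z\in\overline{\mathbb B}:\operatorname{Re}z_1>0\}$. Its *base* is its intersection with $\mathbb S$.

**Lemma 7.** *A chart $\Phi$ on the base of $U$ extends smoothly to $U$, and maps $U\cap\mathbb B$ holomorphically into $\Omega$. The set $E=\Phi^{-1}(\operatorname{Sing}\Omega)$ is closed and discrete in $U$, and $\Phi$ is a local diffeomorphism off $E$. On each compact subset of $U$, the fibers of $\Phi$ have bounded cardinality.*

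*Proof.* The extension as a map to $\mathbb C^N$ is the classical extension of CR functions from a spherical cap [Ru, Chapter 18]. Its differential is injective along the base.

Let $\varrho$ be a plurisubharmonic defining function for $\Omega$ on a neighborhood of $\overline\Omega$ in $Y$, negative on $\Omega$. By uniqueness, $\Phi$ takes values in $Y$. The set of $c$ for which the slice $U\cap\{z_1=c\}$ maps into $\overline\Omega$ is nonempty and closed. It is open by the maximum principle for $\varrho\circ\Phi$ on slices. So $\Phi(U)\subset\overline\Omega$, and the strong maximum principle gives $\Phi(U\cap\mathbb B)\subset\Omega$.

The union of $E$ and the critical set is analytic and avoids a neighborhood of the base. On a component of positive dimension, $\operatorname{Re}z_1$ would attain its maximum and so be constant. The component would then be compact, which is impossible. Hence the union is discrete. A Jacobian has no isolated zeros when $n\ge2$, so there are no critical points off $E$. Finally, $\Phi$ is locally injective off $E$ and is a finite map near each point of $E$. This bounds the fibers. ∎

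**Proposition 8.** *Assume (1), and let $\Phi$ be an extended chart on a cap $U$. Let $H$ be a complex hyperplane with $H\cap\overline{\mathbb B}\subset U$. Then there are no $\zeta\in H\cap\mathbb B$ and nonquadratic $\gamma\in\mathcal G$ such that*
$$\gamma\zeta\in H,\qquad\gamma\zeta\ne\zeta,\qquad\Phi\circ\gamma=\Phi\ \text{ near }\zeta .$$

*Proof.* Suppose otherwise, and take $U$ to be the standard cap. Perturbing $\zeta$ and $H$, we may assume $\zeta\notin E$. Write $H_w=\{z:z\cdot\bar w=1\}$. Since $0\notin H$, we have $H=H_{w^0}$ with $|w^0|>1$. Since $w^0/|w^0|^2\in H\cap\mathbb B$, we have $\operatorname{Re}w^0_1>0$.

For $0<s\le1$, a point $z\in H_{sw^0}\cap\overline{\mathbb B}$ has $sz\in H\cap\overline{\mathbb B}$, so $z\in U$. Hence there are $\epsilon>0$ and a connected open set $\mathcal W\ni w^0$ meeting $\mathbb B$ such that
$$\operatorname{Re}w_1>4\epsilon,\qquad H_w\cap\overline{\mathbb B}\subset\{\operatorname{Re}z_1>4\epsilon\}\qquad(w\in\mathcal W). \tag{6}$$
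Choose a smooth cutoff $\chi$ depending only on $\operatorname{Re}z_1$, equal to $0$ for $\operatorname{Re}z_1\le2\epsilon$ and to $1$ for $\operatorname{Re}z_1\ge3\epsilon$, with $d\chi=0$ near $E$. Let $U'=\mathbb B\cap\{\operatorname{Re}z_1>\epsilon\}$.

**An integral formula.** Put $\theta=(1-|t|^2)/(1-w_1\bar t)$. For $a\in A^2(U')$ and $w=(w_1,w')\in\mathcal W$, define
$$\mathcal R_w(a)=\frac1\pi\int_{|t|<1}\frac{\chi_{\bar t}(t)}{w_1-t}\,\theta^n\,a(t,\theta w')\,dA(t).$$
For $t\in\operatorname{supp}d\chi$ with $|t|\le1$, condition (6) gives $|1-w_1\bar t|>\sqrt{1-|t|^2}\,|w'|$. Thus $(t,\theta w')$ lies in $U'$ at distance at least $c(1-|t|^2)$ from its boundary, locally uniformly in $w$. The mean value inequality gives $|\theta^na(t,\theta w')|\le C\|a\|$. So $\mathcal R_w$ is a bounded functional depending holomorphically on $w\in\mathcal W$.

For $w\in\mathcal W\cap\mathbb B$ we claim that
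$$a(w)=P_{\mathbb B}(\chi a)(w)+\mathcal R_w(a). \tag{7}$$
As $U'$ is bounded and convex, it suffices to check this for polynomials $a$ homogeneous of some degree $d$ in $z'$. Integrating over $z'$ gives
$$P_{\mathbb B}(\chi a)(w)=\frac{n+d}{\pi}\int_{|t|<1}\chi(t)\,a(t,w')\frac{\theta^{n+d-1}}{(1-w_1\bar t)^2}\,dA(t).$$
Since $\theta_{\bar t}=(w_1-t)/(1-w_1\bar t)^2$, equation (7) is the Cauchy–Pompeiu formula for $\chi\,\theta^{n+d}a(t,w')$ at $t=w_1$.

**Continuation.** Put
$$b_w=\frac{n!}{\pi^n}(1-z\cdot\bar w)^{-m}dz,\qquad\sigma_w=\Phi_*(\chi b_w),\qquad\beta_w=\Phi_*(\bar\partial\chi\wedge b_w),$$
where $\Phi_*$ sums over preimages. By Lemma 7, $\Phi^*:A^2(X)\to A^2(U')$ is bounded. So $\mathcal R_w(\Phi^*\alpha)=\langle\alpha,e_w\rangle$ for some $e_w\in A^2(X)$ depending antiholomorphically on $w\in\mathcal W$. By (6) and Lemma 7, $\beta_w$ is a $\bar\partial$-closed $L^2$ form, also antiholomorphic in $w\in\mathcal W$. Define
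$$\kappa_w=\sigma_w-S\beta_w+e_w .$$
For $w\in\mathcal W\cap\mathbb B$, (7) and (H1) show that $\kappa_w$ represents the functional $\alpha\mapsto(\Phi^*\alpha)(w)$. Thus it is the Bergman kernel of $X$, pulled back by $\Phi$ in the second variable.

Now fix any $(x,\tilde w)\in X\times\mathcal W$. Let $\psi_i$ be the local inverses of $\Phi$ at $x$ with $\psi_i(x)\in H_{\tilde w}$. Near $(x,\tilde w)$, the form $\kappa_w-\sum\psi_i^*b_w$ is $\bar\partial$-closed on $X$ and is an antiholomorphic $L^2$-valued function of $w$. It is therefore jointly holomorphic in $(x,\bar w)$.

So $\kappa$ is meromorphic in $(x,\bar w)$ on the connected manifold $X\times\mathcal W$, and it satisfies (1) by the identity theorem. At $(\Phi(\zeta),w^0)$, use $\Phi$ near $\zeta$ as a coordinate system on $X$. Then $\kappa$ has exactly the form excluded by Lemma 6. ∎

## 5. Proof of Theorem 1

The Bergman metric of the ball is Einstein. Conversely, assume that the metric of $X$ is Einstein. By Theorem 2 and Proposition 3, $\partial\Omega$ is strongly pseudoconvex and spherical, and (1) holds. So Section 4 applies.

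Identify $\mathbb B$ projectively with $\mathcal U=\{(z,\tau)\in\mathbb C^{n-1}\times\mathbb C:\operatorname{Im}\tau>|z|^2\}$. Then $\mathbb S=\mathbb H\cup\{\infty\}$, where $\mathbb H=\partial\mathcal U$ is the Heisenberg group. The sets $\overline{\mathcal U}\cap\{|\tau|<R\}$ are caps.

### Case I: some chart $\Phi$ is defined on all of $\mathbb H$

Lift $\Phi$ to the universal cover $\widetilde M$. Normalize the developing map $\operatorname{dev}:\widetilde M\to\mathbb S$ so that the lift is a section over $\mathbb H$. Its image is open and closed in the connected set $\widetilde M\setminus\operatorname{dev}^{-1}(\infty)$. So $\operatorname{dev}$ is injective on a dense open set, and hence is injective. Thus $\widetilde M$ is $\mathbb H$ or $\mathbb S$, and $\Phi$ is the covering map, with deck group $\Gamma\subset\mathcal G$.

**(a) $\widetilde M=\mathbb H$.** The group $\Gamma$ acts freely and cocompactly by Heisenberg similarities. A similarity that is not an isometry has a fixed point, so $\Gamma\subset\mathbb H\rtimes U(n-1)$. By Auslander's Bieberbach theorem [Au], $\Gamma$ contains a cocompact lattice of translations. In particular it contains an element
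$$\gamma(z,\tau)=(z+b,\ \tau+2iz\cdot\bar b+i|b|^2+c),\qquad b\ne0,\ c\in\mathbb R .$$
Its minimal polynomial is $(x-1)^3$. By Lemma 7, $\Phi$ extends to $\mathcal U$, where $\Phi\gamma=\Phi$. Choose $z$ with $2iz\cdot\bar b+i|b|^2+c=0$, and choose $R>|z|^2$. The point $\zeta=(z,iR)$, the hyperplane $\{\tau=iR\}$ and the cap $\{|\tau|<2R\}$ contradict Proposition 8.

**(b) $\widetilde M=\mathbb S$.** Now $\Gamma$ is finite and acts freely on $\mathbb S$. In ball coordinates we may assume $\Gamma\subset U(n)$. By Hartogs–Bochner extension and Lemma 7, $\Phi$ induces a finite proper map $\mathbb B/\Gamma\to\Omega$. It has degree one, as one sees near $M$. By normality it is an isomorphism. The kernel of $X$ pulls back to
$$k=\frac{n!}{\pi^n}\sum_{\gamma\in\Gamma}\frac{\det\gamma}{(1-\gamma z\cdot\xi)^{m}}$$
(see [HL, §5]). This rational function satisfies (1) on $\mathbb C^{2n}$.

Suppose $\gamma\in\Gamma$ is not scalar. It has at least two distinct eigenvalues, and none equals $1$. So $\operatorname{diag}(1,\gamma)$ is nonquadratic. For generic $z$, the equations $z\cdot\xi=\gamma z\cdot\xi=1$ have a solution. This contradicts Lemma 6.

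Hence $\Gamma$ is the scalar group of some order $d$, and $k$ is a function of $t=z\cdot\xi$. With $y=tk'/k$, equation (1) reads
$$y^{n-1}y'=C_nt^{n-1}k .$$
A zero of $k$ in $\mathbb C^*$ would give a pole on the left. Since $k(\infty)=0$, it follows that $k=ct^a(1-t^d)^{-m}$ with $0\le a<md$. Then
$$y=\frac{a+(md-a)t^d}{1-t^d}.$$
If $a>0$, the left side vanishes at a point where the right side does not. So $a=0$. Comparing orders at $t=0$ gives $nd-1=n-1$. Thus $d=1$ and $\Omega\cong\mathbb B$.

### Case II: no chart is defined on all of $\mathbb H$

We show that this case is impossible.

**Step 1: compactness of charts.** Fix a positive contact form $\theta_M$ on $M$. Define $\mu_\Phi>0$ by $\Phi^*\theta_M=\mu_\Phi^2\theta_{\mathbb H}$. This is the dilation factor of $\Phi$ for the Carnot–Carathéodory metrics.

For $g\in\mathcal G$, viewed as a map from $\mathbb H$ to the round sphere, the corresponding factor is a fixed multiple of $|\langle\hat x,A_g\rangle|^{-1}$. Here $\hat x=(1,z,\tau)$, the bracket is the Hermitian form defining $\mathcal U$, and $A_g$ is a unit vector representing the preimage under $g$ of the center of the ball.

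If $g_j\to\infty$ in $\mathcal G$, then along a subsequence these preimages tend to a *repelling point* $b\in\mathbb S$. Off $b$, the maps $g_j$ converge locally uniformly to a constant. The formula shows that, locally uniformly off $b$,
$$\mu_{g_j}\to0,\qquad\frac{\mu_{g_j}(x')}{\mu_{g_j}(x)}\to\frac{|\langle\hat x,\hat b\rangle|}{|\langle\hat x',\hat b\rangle|}. \tag{8}$$
If $b\in\mathbb H$, the factors $\mu_{g_j}$ are unbounded in every neighborhood of $b$.

Let $\Phi_j$ be charts on sets exhausting a connected open $O\subset\mathbb H$, with $\mu_{\Phi_j}$ locally uniformly bounded. A subsequence converges locally uniformly by Arzelà–Ascoli. Locally $\Phi_j=\Psi g_j$ for a fixed injective chart $\Psi$. The preceding remarks and the connectedness of $O$ leave two possibilities:

* the limit is a chart $\Phi_\infty$, and locally $\Phi_j=\Phi_\infty g_j$ with $g_j\to I$;
* the limit is constant, and $\mu_{\Phi_j}\to0$.

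In Case II the boundedness hypothesis is automatic. Suppose $\mu_{\Phi_j}(x_j)\to\infty$ with $x_j$ in a compact subset of $O$. For a small fixed $\epsilon$, maximize $(\epsilon-\operatorname{dist}(x,x_j))\mu_{\Phi_j}(x)$ on the $\epsilon$-ball about $x_j$, and rescale at the maximum point. This gives charts on balls exhausting $\mathbb H$, with $\mu\le2$ and $\mu(0)=1$. A limit of these is a chart on $\mathbb H$, which is excluded.

**Step 2: a maximal half-space.** Use Euclidean coordinates $(z,\operatorname{Re}\tau)$ on $\mathbb H$. Take a chart near $\infty$. It is defined outside some closed Euclidean ball $Q$. Put $O_c=\mathbb H\cap\{\operatorname{Re}z_1>c\}$. Let $c_0$ be the infimum of those $c$ for which this chart extends from $O_c\setminus Q$ to $O_c$. In Case II, $c_0$ is finite, and we obtain a chart $\Phi$ on $O_{c_0}$.

There is a point of $\partial O_{c_0}$ across which $\Phi$ does not extend as a chart. Otherwise, extensions to Euclidean balls centered on $\partial O_{c_0}$ would agree on overlaps. By compactness of $Q$, we could then decrease $c_0$.

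After a Heisenberg translation, this point is $0$ and the half-space is $O=O_0$. Put
$$\delta_s(z,\tau)=(e^{-s}z,e^{-2s}\tau),\qquad\Phi_s=\Phi\circ\delta_s:O\to M .$$

**Step 3: recurrence.** Fix $x_0\in O$ and put $\mu(s)=\mu_{\Phi_s}(x_0)$. We claim that $\mu(s)\not\to0$ as $s\to\infty$.

Otherwise choose $s_j\to\infty$ with $\mu(s_j+1)\le\mu(s_j)$. By Step 1 we may assume that $\Phi_{s_j}$ tends to a constant $p$. Fix an injective chart $\Psi$ whose image contains $p$. On each compact subset of $O$ we eventually have $\Phi_{s_j}=\Psi g_j$, where $g_j\to\infty$. Pass to a subsequence with repelling point $b$.

If $b=0$, then $|\langle\hat x,\hat b\rangle|$ is proportional to $|\tau|$. So (8) gives
$$\frac{\mu(s_j+1)}{\mu(s_j)}=e^{-1}\frac{\mu_{\Phi_{s_j}}(\delta_1x_0)}{\mu_{\Phi_{s_j}}(x_0)}\longrightarrow e>1,$$
a contradiction. If $b\ne0$, then for large $j$ the map $g_j$ sends a small Euclidean ball about $0$ into the domain of $\Psi$. Then $\Psi g_j$ extends $\Phi_{s_j}$ across $0$, again a contradiction. This proves the claim.

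By Step 1 there are therefore $s_j\to\infty$ and a chart $\Phi_\infty$ on $O$ such that, near $x_0$,
$$\Phi_{s_j}=\Phi_\infty\circ g_j,\qquad g_j\to I . \tag{9}$$

**Step 4: a self-intersecting hyperplane.** Let
$$\widehat O=\overline{\mathcal U}\cap\{\operatorname{Re}z_1>0\},\qquad U=\overline{\mathcal U}\cap\{|z_1+i\tau-\tfrac14|<\tfrac14\}.$$
The Heisenberg translation $(z,\tau)\mapsto(z-e_1/2,\ \tau-iz_1+i/4)$ sends $U$ to $\{|\tau|<1/4\}$, so $U$ is a cap. On $U$ we have $\operatorname{Re}z_1>\operatorname{Im}\tau\ge0$, so $U\subset\widehat O$.

Every compact subset of $\widehat O$ lies in $\delta_{-s}U$ for large $s$. Shrinking these caps slightly exhibits $\widehat O$ as an increasing union of caps. By Lemma 7, all our charts extend to $\widehat O$. The identity (9) then holds on any fixed compact subset of $\widehat O$ for large $j$.

For $j<l$ put
$$L=s_l-s_j,\qquad g=g_l^{-1}g_j,\qquad\gamma=\delta_Lg,\qquad H=\{z_1+i\tau=e^{-L}/2\}.$$
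We take $j$ and $L$ large, so that $g$ is close to $I$. Then $H\cap\overline{\mathcal U}\subset U$, and the projective closure of $H$ does not contain $\infty$. Consider the interior point $\zeta_0=(\tfrac12,0,\dots,0,\tfrac i2)$ of $\widehat O$. On a fixed neighborhood of it, (9) gives
$$\Phi_{s_j}\gamma=\Phi_{s_l}g=\Phi_\infty g_j=\Phi_{s_j}.$$

The conditions $\zeta\in H$ and $\gamma\zeta\in H$ say that
$$\zeta\in\{z_1+i\tau=e^{-L}/2\},\qquad g\zeta\in\{z_1+ie^{-L}\tau=1/2\}.$$
As $j,L\to\infty$, these become $z_1+i\tau=0$ and $z_1=1/2$. Those two hyperplanes meet transversally at $\zeta_0$. So for large $j,L$ there is a solution $\zeta$ near $\zeta_0$. Also $\gamma\zeta\ne\zeta$, because $\gamma\zeta$ is near $0$.

Finally, $\delta_L$ is represented by $\operatorname{diag}(e^L,I_{n-1},e^{-L})$. Thus $\gamma$ has a representative preserving the Hermitian form with trace $e^L(1+o(1))$. It therefore has an eigenvalue of modulus greater than $1$. Since the form has Lorentzian signature, it also has an eigenvalue of modulus less than $1$, and $n-1\ge1$ eigenvalues of modulus $1$. So $\gamma$ is nonquadratic.

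The chart $\Phi_{s_j}$ on $U$, together with $H$, $\zeta$ and $\gamma$, contradicts Proposition 8. Case II is impossible, and Theorem 1 is proved. ∎

## References

[Au] L. Auslander, *Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups*, Ann. of Math. 71 (1960).

[Ca] D. Catlin, *Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains*, Ann. of Math. 126 (1987).

[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ENS 15 (1982).

[Fe] C. Fefferman, *Monge–Ampère equations, the Bergman kernel, and geometry of pseudoconvex domains*, Ann. of Math. 103 (1976).

[FK] G. Folland and J. J. Kohn, *The Neumann Problem for the Cauchy–Riemann Complex*, Princeton, 1972.

[HL] X. Huang and X. Li, *Bergman–Einstein metric on a Stein space with a strongly pseudoconvex boundary*, arXiv, 2020.

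[HX] X. Huang and M. Xiao, *Bergman–Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries*, J. Reine Angew. Math. 770 (2021).

[Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[Ke] N. Kerzman, *The Bergman kernel function. Differentiability at the boundary*, Math. Ann. 195 (1972).

[Ru] W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.
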